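# Rational points on pencils of quadric surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Manin's conjecture, in its thin set form and with Peyre's constant, is proved for every smooth hypersurface of bidegree $(1,2)$ in $\mathbb P^1\times\mathbb P^3$ over $\mathbb Q$. The rational points are shown to be equidistributed, and the contribution of the split fibres is evaluated.

## 1. Introduction

Two quadratic forms $Q_1,Q_2$ in four variables over $\mathbb Q$ define a threefold $V\subset\mathbb P^1\times\mathbb P^3$ by
$$x_1Q_1(y)+x_2Q_2(y)=0. \tag{1}$$
We suppose that $V$ is smooth and, as we may, that the $Q_i$ have integral symmetric matrices $A_i$. Write $Q_x(y)$ for the left hand side of (1), and put
$$A_x=x_1A_1+x_2A_2,\qquad D(x)=\det A_x,\qquad \mathbf Q=(Q_1,Q_2).$$
The binary quartic $D$ has four distinct roots, and $\mathbf Q=0$ defines a smooth curve $C$ of genus one. The first projection fibres $V$ into quadric surfaces $V_x$. The second is the blow-up of $\mathbb P^3$ along $C$, with exceptional divisor $E=\mathbb P^1\times C$. These are the Fano threefolds of Mori–Mukai type 2.25.

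If a rational point is represented by primitive integer vectors $x,y$, then $H=|x||y|^2$ is an anticanonical height, where $|\cdot|$ is the euclidean norm. Manin's conjecture [FMT] predicts that the number of points of height at most $B$ has order $B\log B$. However, $E$ may contain $\gg B^2$ such points, and a single fibre of square discriminant may contain $\gg B\log B$. Let $\Omega$ be the thin set of rational points that lie on $E$ or for which $D(x)$ is a square, zero included.

**Theorem 1.** *Let $H$ and $\tau$ be the height and the Tamagawa measure attached to any adelic metric on the anticanonical bundle of $V$. Then, for every continuous function $f$ on the adelic space $V(\mathbb A)$,*
$$\lim_{B\to\infty}\frac1{B\log B}\sum_{\substack{P\in V(\mathbb Q)\setminus\Omega\\ H(P)\le B}}f(P)=\frac14\int f\,d\tau .$$

In particular, the number of points outside $\Omega$ is asymptotic to $c_VB\log B$, where $c_V=\frac14\tau(V(\mathbb A))$. This is Peyre's prediction [P1, P2]. Indeed, $V$ is rational, and its effective cone is spanned by $\mathcal O(1,0)$ and $\mathcal O(E)=\mathcal O(-1,2)$, so that Peyre's cone constant is $\iint_{0\le u\le 2v}e^{-u-2v}\,du\,dv=\frac14$. For the height $|x||y|^2$, which we use from now on,
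$$\tau=\tau_\infty\prod_p\Big(1-\frac1p\Big)^2\tau_p,\qquad d\tau_v=\frac{dy_1\,dy_2\,dy_3}{|y|_v^2\,|\mathbf Q(y)|_v}\quad\text{on the chart } y_4=1. \tag{2}$$

The problem goes back to a question of Peyre, and Elsenhans [El] proposed the set $\Omega$ on numerical evidence. Bonolis, Browning and Huang [BBH] proved the asymptotic formula for pencils $Q_x=\sum L_i(x)y_i^2$, where the $L_i$ are integral linear forms with coprime coefficients and $C(\mathbb R)=\emptyset$. They remark that further work would remove the last two conditions. The diagonal shape is a more serious restriction. It forces $D$ to split into linear factors over $\mathbb Q$, and so excludes almost all pencils. Theorem 1 needs none of these hypotheses, and it adds equidistribution.

One can also count on Zariski open sets. If $D(x)$ is a non-zero square, then $V_x$ either has no rational point or is isomorphic to $\mathbb P^1\times\mathbb P^1$. It contains $(c(x)+o(1))B\log B$ points of height at most $B$, with $c(x)>0$ in the second case [P1].

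**Theorem 2.** *Let $U\subset V$ be a non-empty Zariski open set disjoint from $E$ and from the singular fibres. Then*
$$\#\{P\in U(\mathbb Q):H(P)\le B\}\sim\Big(c_V+\sum_xc(x)\Big)B\log B,$$
*where the convergent sum runs over the $x\in\mathbb P^1(\mathbb Q)$ for which $D(x)$ is a square and $V_x$ meets $U$. If $C(\mathbb Q)$ is infinite, this sum is positive for every such $U$.*

Thus, when $C(\mathbb Q)$ is infinite, Manin's order of magnitude is correct on all small open sets, but Peyre's constant is correct on none. For the geometry behind such exceptional sets, see [LST] and [Ga].

We prove Theorem 1 by a hyperbola argument, cutting the range at $|x|=B^{1/4}$. The circle method applies below the cut, congruences along $C$ apply above it, and an upper bound covers a neighbourhood of the cut. This plan is that of Browning and Heath-Brown [BH2] and of [BBH], and the lattices in Section 3 occur in [BBH].

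Two devices replace the diagonal structure. Lemma 6 shows that *any* sparse set of fibres of non-square discriminant is negligible, so that the asymptotic formula from the circle method is needed only on well-behaved fibres. Lemma 4 controls the lattices through their duals, by means of the Chow form of $C$.

Implicit constants may depend on $V$, on the test functions introduced in Section 5, on the arbitrarily small number $\varepsilon>0$ and on the arbitrarily large number $N$. A prime is *good* if it exceeds a suitable constant depending on $V$.

## 2. The discriminant

Unless stated otherwise, $x$ denotes a primitive vector in $\mathbb Z^2$, and $X,Y\ge1$. We write $x\sim X$ for $X\le|x|<2X$. Call $x$ *ordinary* if $D(x)$ is not a square. In that case $\chi_x$ is the primitive character belonging to $\mathbb Q(\sqrt{D(x)})$. When $D(x)\neq0$, let $s=s(x)$ be the squarefull part of $|D(x)|$, and put
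$$\kappa=\kappa(x)=|x|^4/|D(x)|\gg1 .$$
Let $Q_x^*$ be the form with matrix $\operatorname{adj}A_x$. Let $N_x(Y)$ be the number of primitive zeros $y$ of $Q_x$ with $|y|\le Y$.

Over $\mathbb C$ the pencil can be written as $\sum L_i(x)y_i^2$ with pairwise non-proportional $L_i$. Hence $A_x$ has rank at least $3$ for all complex $x\ne0$. It follows that three eigenvalues of $A_x$ have modulus $\asymp|x|$, the fourth has modulus $\asymp|x|/\kappa$, and the $3\times3$ minors have bounded greatest common divisor.

We use four known estimates. Hasse's bound for the curve $t^2=D(x)$ gives
$$\sum_{x\bmod p}\Big(\frac{D(x)}p\Big)\ll p^{3/2}. \tag{3}$$
The Mordell–Weil theorem and the theory of heights on the same curve give
$$\#\{x:|x|\le X,\ x\text{ not ordinary}\}\ll X^\varepsilon. \tag{4}$$
Heath-Brown's uniform bound for forms of rank at least $3$ [H2, Theorem 2] gives
$$N_x(Y)\ll Y^{2+\varepsilon}. \tag{5}$$
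Finally, if $D(x)\ne0$ and $s\le Y^{1/20}$, then [BH1, Theorem 1.1] states that
$$N_x(Y)\ll\Pi(x,Y)\,s^{1/4+\varepsilon}\kappa^{5/8}\big(Y^{4/3}+Y^2|D(x)|^{-1/4}\big), \tag{6}$$
where
$$\Pi(x,Y)=\prod_{p\mid D(x)}\Big(1+\frac1p\Big)\prod_{p\le Y}\Big(1+\frac1p\Big(\frac{D(x)}p\Big)\Big).$$

**Lemma 1.** *Let $d\in\mathbb N$ and $t,R\ge1$.*

*(i) There are $O(d^\varepsilon(X^2/d+1))$ vectors $x\sim X$ with $d\mid D(x)$. Of these, $O(d^\varepsilon(X^2/(td)+1))$ have $\kappa\ge t$.*

*(ii) If $e$ is an integer with $0<|e|\ll X^4$, then $eD(x)$ is a square for $O(X^{3/2+\varepsilon})$ vectors $x\sim X$.*

*(iii) There are $O(X^{2+\varepsilon}R^{-1/2}+X^{15/8+\varepsilon})$ ordinary $x\sim X$ with $s>R$.*

*Proof.* Since $D$ is separable, the condition $d\mid D(x)$ places $x$ in one of $O(d^\varepsilon)$ lattices of determinant $d$. The condition $\kappa\ge t$ places $x$ in one of $O(1)$ rectangles of area $O(X^2/t)$ centred at the origin. A centred convex set of area $v$ contains $O(1+v/d)$ primitive points of such a lattice. This gives (i).

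In (ii), by (3), about half of the classes modulo $p$ are excluded for every good $p\nmid e$. The two-dimensional large sieve [Se, Chapter 12] with the primes $p\le X^{1/2}$ gives the result.

For (iii), sum (i) over squarefull $d\in(R,X^3]$. This yields $O(X^{2+\varepsilon}R^{-1/2}+X^{3/2+\varepsilon})$. If $s>X^3$, write $D(x)=em^2$ with $e$ squarefree. Then $s\le m^3$, so $m>X$. For $m\le X^{15/8}$ apply (i) with $d=m^2$. For larger $m$ we have $e\ll X^{1/4}$, and we apply (ii). ∎

**Lemma 2.** *Fix $n$ and $K\ge1$. For each prime $p$ let $\theta_p:\mathbb Z^n\to[-K,K]$ have period $p$ and mean value at most $Kp^{-1/2}$ in modulus. If $T\ge1$ and $z\le T^K$, then*
$$\sum_{|a|\le T}\exp\Big(\sum_{p\le z}\frac{\theta_p(a)}p\Big)\ll_{n,K} T^n .$$

*Proof.* At the cost of a bounded factor we may assume that $z\le T^{1/3}$, that all means vanish, and that $|\theta_p|\le2K$. For $p\ne p'$ one then has $\sum_{|a|\le T}\theta_p(a)\theta_{p'}(a)\ll pp'T^{n-1}$. Hence, for $2\le u\le z$,
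$$\sum_{|a|\le T}\Big(\sum_{u<p\le z}\frac{\theta_p(a)}p\Big)^2\ll \frac{T^n}u+z^2T^{n-1}\ll\frac{T^n}u .$$
So, for every $u\geq2$, the summand in the lemma is $O((\log u)^{2K})$ with at most $O(T^n/u)$ exceptions. Sum over dyadic $u$. ∎

We deduce that, uniformly in $Y$,
$$\sum_{x\sim X\text{ ordinary}}\Pi(x,Y)^{16}\ll X^2. \tag{7}$$
To see this, put $z=(2X)^4$. For $1<\sigma\le2$ one has the one-sided bound $-L'/L(\sigma,\chi_x)\le O(\log z)$ [Da, Chapter 14]. If $Y>z$, it follows that
$$\sum_{z<p\le Y}\frac{\chi_x(p)}p=-\int_{1+1/\log Y}^{1+1/\log z}\frac{L'}L(\sigma,\chi_x)\,d\sigma+O(1)\le O(1).$$
Only $O(1)$ primes $p>z$ divide $D(x)$. The primes $p\le z$ are covered by Lemma 2 and (3).

Call an ordinary $x\sim X$ *typical* if

(a) $\big|\sum_{m\le t}\chi_x(m)\big|\le tX^{-1/200}$ for all $t\ge X^{1/4}$, and

(b) $Q_x^*$ has no integer zero $a$ with $0<|a|\le X^{51/100}$.

**Lemma 3.** *All but $O(X^{15/8})$ of the $x\sim X$ are typical.*

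*Proof.* Let $X$ be large and $\delta=1/200$. The conductor of $\chi_x$ is $O(X^4)$, so (a) is trivial for $t\ge X^5$. For smaller $t$ it suffices to check (a), with half the stated bound, at $O(X^\delta\log X)$ points in a geometric progression of ratio $1+\frac14X^{-\delta}$.

At each such point $t^{32}\ge X^8$. The large sieve, applied to the $32$nd power of the character sum, gives
$$\sum_\chi\Big|\sum_{m\le t}\chi(m)\Big|^{64}\ll t^{64}X^\varepsilon,$$
where $\chi$ runs over the primitive characters of conductor $O(X^4)$. Thus (a) fails for $O(X^{65\delta+\varepsilon})$ characters. By Lemma 1(ii), it fails for $O(X^{1.83})$ vectors $x$.

In diagonal coordinates, $Q_x^*(a)=\sum_ia_i^2\prod_{j\ne i}L_j(x)$. For $a\ne0$ this is a non-zero cubic form in $x$, so each $a$ spoils (b) for at most six $x$. The polynomial $Q_x^*(a)$ is irreducible, because it has rank $4$ in $a$ and no factor depending on $x$ alone. Hence the $a$ for which the cubic has a rational root form a thin set. By Cohen's theorem [Se, Chapter 13], this set has $O(T^{7/2}\log T)$ integer points with $|a|\le T$. Take $T=X^{51/100}$, and recall (4). ∎

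## 3. The base curve

Let $C_g$ be the set of $P\in(\mathbb Z/g\mathbb Z)^4$ with $(P,g)=1$ and $\mathbf Q(P)\equiv0$, taken modulo multiplication by units. Put $\rho(g)=\#C_g$. For $a\in\mathbb Z^4$, let $\rho_a(g)$ count the $P\in C_g$ with $a\cdot P\equiv0 \pmod g$. Both functions are multiplicative.

Since $C$ is smooth, Hensel's lemma shows that for $1\le j\le k$ a point of $C_{p^j}$ has $O(p^{k-j})$ lifts to $C_{p^k}$. For good $p$ it has exactly $p^{k-j}$ lifts, and $\rho(p)=p+O(p^{1/2})$. Consequently
$$\rho(p^k)\ll p^k,\qquad\sum_{g\le G}\rho(g)\ll G^2, \tag{8}$$
and for $d\mid g$ a point of $C_d$ has $O(g^{1+\varepsilon}/d)$ lifts to $C_g$.

**Lemma 4.** *For $a\ne0$, $G\ge1$ and $T>0$, one has*
$$\sum_{g\le G}\frac{\rho_a(g)}g\ll(G|a|)^\varepsilon,\qquad\sum_{0<|a|\le T}\sum_{g\le G}\frac{\rho_a(g)}g\ll(T^4+G^{1/2})\log2G .$$

*Proof.* Let $R(a,b)$ be the resultant of $Q_1$, $Q_2$, $a\cdot y$ and $b\cdot y$. It is an integral form of bidegree $(4,4)$. Over $\overline{\mathbb Q}_p$ we have
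$$R(a,b)=r\prod_{i=1}^4(b\cdot P_i),$$
where the $P_i$ are the points of $C$ on the plane $a\cdot y=0$, normalised by $|P_i|_p=1$.

The coefficients of $R(a,\cdot)$ are quartic forms in $a$ without a common non-trivial zero, because $C$ lies in no plane. By Gauss's lemma, $v_p(r)\le4v_p(a)+O(1)$, and $v_p(r)=0$ for good $p\nmid a$.

Let $P\in\mathbb Z_p^4$ represent a point counted by $\rho_a(p^k)$. Then $p^k\mid R(a,b)$ for every integral $b$ over $\overline{\mathbb Q}_p$ with $b\cdot P=0$. For a generic such $b$ one has $|b\cdot P_i|_p=|P\wedge P_i|_p$ for all $i$. So $P$ lies within projective distance $p^{-(k-v_p(r))/4}$ of some $P_i$.

If $k>v_p(r)$, the points $P$ therefore fall into at most four classes modulo $p^j$, where $j=\lceil(k-v_p(r))/4\rceil$. Hence $\rho_a(p^k)\ll p^{k-j}$. With (8), we find that $\ell_p(a)=\sum_{k\ge0}\rho_a(p^k)p^{-k}$ satisfies
$$\ell_p(a)\ll1+v_p(a),\qquad\text{and}\qquad \ell_p(a)\le1+K/p\ \text{ for good }p\nmid a,$$
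with a constant $K$. The sum over $g$ is at most $\prod_{p\le G}\ell_p(a)$, and the first claim follows.

Let $p$ be good. For all but $O(p^3)$ classes $a\bmod p$, the plane $a\cdot y=0$ contains no tangent to $C$ at a point of $C(\mathbb F_p)$. For these classes $\rho_a(p^k)=\rho_a(p)\le4$ for all $k\ge1$, and we put $\theta_p(a)=\rho_a(p)$. For the other classes put $\theta_p(a)=K$. If $p$ is not good, put $\theta_p=1$.

The mean of $\rho_a(p)$ over $a$ is $\rho(p)/p$. So the mean of $\theta_p$ is $1+O(p^{-1/2})$, and
$$\prod_{p\le G}\ell_p(a)\ll\gcd(a)^\varepsilon(\log2G)\exp\Big(\sum_{p\le G}\frac{\theta_p(a)-1}p\Big).$$
We may assume that $T\ge G^{1/8}$. Cauchy's inequality and Lemma 2 then give the second claim. ∎

If $y$ is primitive and $\mathbf Q(y)\ne0$, then (1) is equivalent to
$$x=\pm\mathbf Q(y)^\perp/g,\qquad g=\gcd(Q_1(y),Q_2(y)), \tag{9}$$
where $\mathbf Q^\perp=(Q_2,-Q_1)$.

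**Lemma 5.** *Let $\delta>0$. The number of primitive solutions of (1) with $x\sim X$, $y\sim Y$ and $0<|\mathbf Q(y)|\le\delta|y|^2$ is*
$$\ll\delta XY^2+Y^4X^{-2}(\log2Y)^2 .$$

*Proof.* Consider the solutions with $g\sim G$, and put $\lambda=GX/Y^2$. By (9) we have $|\mathbf Q(y)|\asymp\lambda|y|^2$, so $\lambda\ll\min(1,\delta)$. As $C$ is smooth, $y$ lies in one of $O(1/\lambda)$ centred boxes with sides of order $Y,\lambda Y,\lambda Y,\lambda Y$. Indeed, when $\lambda$ is small, $y/|y|$ is within $O(\lambda)$ of the real curve, and otherwise one box suffices.

Also, $y$ lies in the lattice $\mathbb ZP+g\mathbb Z^4$ for some $P\in C_g$. This lattice has determinant $g^3$, and its dual is $g^{-1}\{a\in\mathbb Z^4:g\mid a\cdot P\}$.

Majorise each box by a non-negative function whose Fourier transform is $O(\lambda^3Y^4)$ and is supported in a ball of radius $O(1/(\lambda Y))$. By Poisson summation, (8) and Lemma 4, the number of solutions is
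$$\ll\frac{\lambda^2Y^4}{G^3}\sum_{g\sim G}\Big(\rho(g)+\sum_{0<|a|\ll Y/X}\rho_a(g)\Big)\ll X^2G+Y^4X^{-2}\log2G .$$
Sum over dyadic $G\ll\min(1,\delta)Y^2/X$. ∎

## 4. Plane sections

**Lemma 6.** *There is a constant $c_0>0$ with the following property. If $\mathcal S$ is any set of $\sigma X^2$ ordinary vectors $x\sim X$, then*
$$\sum_{x\in\mathcal S}N_x(Y)\ll(XY)^\varepsilon(\sigma+Y^{-1})^{c_0}\big(XY^2+X^2Y^{4/3}\big).$$

*Proof.* We may assume that $X^{-2}\le\sigma\ll1$. By Lemma 1(i), only $O(1)$ vectors have $\kappa>X^2$. By (5) they contribute $O(\sigma^{1/2}XY^{2+\varepsilon})$, and we remove them. For the rest, Lemma 1(i) gives $\sum\kappa\ll X^{2+\varepsilon}$.

We slice as in [BH1]. By Siegel's lemma, each $y$ with $|y|\le Y$ lies on a plane $a\cdot y=0$ with $a$ primitive and $|a|\ll Y^{1/3}$. Let $N_{x,a}$ be the contribution of this plane to $N_x(Y)$. If $Q_x^*(a)=0$, the section consists of two lines conjugate over $\mathbb Q(\sqrt{D(x)})$, and $N_{x,a}\le2$.

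Now let $Q_x^*(a)\ne0$. Let $\nu=\nu(x,a)$ be the greatest common divisor of the $2\times2$ minors of the Gram matrix of $Q_x$ on the integer points of the plane. Extending a basis to one of $\mathbb Z^4$ and expanding the determinant shows that $\nu\mid D(x)$. We quote three facts from [BH1, Lemmas 2.2 and 2.4–2.7].

- The primitive zeros in the plane lie in $O((XY)^\varepsilon)$ lattices of covolume $\gg|a||Q_x^*(a)|\nu^{-3/2}$.
- The real zeros in the plane with $|y|\le Y$ lie in $O(\log 2XY)$ centred ellipsoids of volume $\ll|Q_x^*(a)|X^3Y^3|a|^{-2}|D(x)|^{-3/2}$.
- A centred ellipsoid of volume $v$ contains $O(1+(v/\det\Lambda)^{1/3})$ primitive zeros from a lattice $\Lambda$ of integer points in the plane.

Together they give the first of the bounds
$$N_{x,a}\ll(XY)^\varepsilon\Big(1+\frac{Y(\kappa\nu)^{1/2}}{X|a|}\Big),\qquad N_{x,a}\ll1+Y|a|^{-1/3}. \tag{10}$$
The third fact alone gives the second.

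Over $\mathbb C$, the restriction of $Q_x$ to a plane has rank at most one exactly when $V_x$ is a cone and the plane is tangent to it. These planes form a union $W$ of four smooth conics in the dual space.

The $2\times2$ minors of the Gram matrix of the six vectors $a_ie_j-a_je_i$ are polynomials in $(x,a)$. Their values are divisible by $\nu(x,a)$, and for $x,a\ne0$ they all vanish only if $a\in W$. Since $x$ is primitive, the Nullstellensatz supplies integral forms $F_1,\dots,F_r$ of equal degree $n$, with common zero set $W$, such that
$$\nu(x,a)\mid\gamma(a):=\gcd(F_1(a),\dots,F_r(a)).$$

We need the following form of Ekedahl's sieve [Ek]: for $T\geq1$ and $R>0$,
$$\#\{|a|\le T:\gamma(a)>R\}\ll T^{4+\varepsilon}R^{-1/n}+T^{3+\varepsilon}. \tag{11}$$
To prove it, choose two coprime integral linear combinations $F,F'$ of the $F_i$. After a unimodular substitution, $F$ contains the monomial $a_1^n$. The resultant of $F$ and $F'$ in $a_1$ is a non-zero polynomial in $a_2,a_3,a_4$, and $\gamma(a)$ divides its value.

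The resultant vanishes for $O(T^3)$ vectors $a$. Otherwise, given $a_2,a_3,a_4$, there are $O(T^\varepsilon)$ choices for $d=\gamma(a)$. The congruence $d\mid F(a)$ then confines $a_1$ to $O(d^\varepsilon)$ classes modulo an integer $\gg d^{1/n}$, as one sees by factoring $F$ in $a_1$ over each $\overline{\mathbb Q}_p$. This proves (11).

We now sum over $x$ and $a$, suppressing factors $(XY)^\varepsilon$. The tangent planes and the terms $1$ in (10) contribute $\sigma X^2Y^{4/3}$. There are $O(T^{1+\varepsilon})$ primitive $a\in W$ with $|a|\le T$. By the second bound in (10), these contribute $X^2Y^{11/9}$.

For the remaining $a$ we use the first bound in (10). If $0<\gamma(a)\le\sigma^{-1/2}$, Cauchy's inequality gives
$$\sum_{x\in\mathcal S}(\kappa\nu)^{1/2}\ll\sigma^{1/4}X^2 .$$
Since $\sum_a|a|^{-1}\ll Y$, these $a$ contribute $\sigma^{1/4}XY^2$.

If $\gamma(a)>\sigma^{-1/2}$, sort the $x$ according to $d=\nu(x,a)$ and the dyadic size $t\ge1$ of $1+\kappa$. Here $d\mid\gamma(a)$, and $td\ll X^4$ because $\nu\mid D(x)$. By Lemma 1(i),
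$$\sum_{x\in\mathcal S}(\kappa\nu)^{1/2}\ll\sum_{d,t}(td)^{1/2}\Big(\frac{X^2}{td}+1\Big)\ll X^2 .$$
By (11), these $a$ contribute $XY^2(\sigma^{1/(2n)}+Y^{-1/3})$. The lemma follows. ∎

As a consequence,
$$\#\{(x,y)\in(V\setminus E)(\mathbb Q):|x|\le X,\ |y|\le Y\}\ll(XY)^\varepsilon XY^2. \tag{12}$$
On a dyadic box with $X\ge Y^{2/3}$ this follows from Lemma 5. On the other boxes it follows from Lemma 6, (4) and (5).

## 5. The circle method

A *test function* is a product $f=f_\infty\prod_pf_p$ of the following kind. The factor $f_\infty\ge0$ is smooth on $\mathbb P^1(\mathbb R)\times\mathbb P^3(\mathbb R)$. For some $M\in\mathbb N$ and each $p\mid M$, the factor $f_p$ is the indicator function of a residue class of $\mathbb P^1\times\mathbb P^3$ modulo $p^{v_p(M)}$. For $p\nmid M$ we have $f_p=1$.

When $p\mid M$, we regard $f_p$ as a function on $\mathbb Z_p^2\times\mathbb Z_p^4$ that vanishes unless both vectors are primitive. Put $f_0=\prod_{p\mid M}f_p$. Fix also a smooth function $\psi\ge0$ with compact support in $(0,\infty)$, and put $\Psi=\int\psi$.

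For $x\sim X$ and $Y\ge2$, let
$$w(u)=\psi(|u|^2)f_\infty(x,u),\qquad F=Q_x/|x|,\qquad Z=|x|^{1/2}Y,$$
and consider
$$\mathcal N(x,Y)=\sum_{y\in\mathbb Z^4,\ Q_x(y)=0}f_0(x,y)\,w(y/Y).$$

We use Heath-Brown's form of the delta method [H1, Theorem 1 and Lemmas 4, 5, 9]. For $n\in\mathbb Z$,
$$\mathbf 1_{n=0}=c_ZZ^{-2}\sum_{q\ge1}\ \sideset{}{^*}\sum_{t\bmod q}e(tn/q)\,h(q/Z,n/Z^2),\qquad c_Z=1+O(Z^{-1}).$$
The smooth function $h(r,t)$ vanishes for $r>\max(1,2|t|)$. For $r,|t|\ll1$ it satisfies
$$\partial_r^i\partial_t^jh(r,t)\ll r^{-1-i-j}\big(r^N+\min(1,(r/|t|)^N)\big). \tag{13}$$
For fixed $\omega\in C_c^\infty(\mathbb R)$ and $r\ll1$, one has $\int h(r,t)\omega(t)\,dt=\omega(0)+O(r)$.

Poisson summation modulo $qM$ yields
$$\mathcal N(x,Y)=c_Z\frac{Y^2}{|x|}\sum_{a\in\mathbb Z^4}\sum_{q\ll Z}q^{-4}S_q(a)I_q(a), \tag{14}$$
where
$$S_q(a)=M^{-4}\sideset{}{^*}\sum_{t\bmod q}\ \sum_{b\bmod qM}f_0(x,b)\,e\Big(\frac{tQ_x(b)}q+\frac{a\cdot b}{qM}\Big),$$
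$$I_q(a)=\int w(u)\,h\Big(\frac qZ,F(u)\Big)e\Big(-\frac{Ya\cdot u}{qM}\Big)du .$$

**Lemma 7.** *For every $x$ one has $S_q(a)\ll q^3(q,D(x))^{1/2}$. Let $x$ be ordinary, and write $q=q_1q_2$, where $q_2$ is the largest divisor of $q$ coprime to $2MD(x)$. Then*
$$S_q(a)=S_{q_1}(a)\,q_2^2\,\chi_x(q_2)\,c_{q_2}(Q_x^*(a)),\qquad S_{q_1}(a)\ll q_1^3s^{1/2},$$
*where $c_q$ is Ramanujan's sum.*

*Proof.* Split $b$ into classes modulo $M$. By squaring and differencing, the sum over each class has squared modulus at most $q^4\#\{z\bmod q:2M^2A_xz\equiv0\}$. This is $O(q^4(q,D(x)))$, because the $3\times3$ minors of $A_x$ have bounded greatest common divisor. The first bound follows.

The function $f_0$ is invariant under multiplication of $b$ by units. So the Chinese remainder theorem splits off from $S_q(a)$, for each $p^k\,\|\,q$ with $p\nmid M$, the corresponding sum with $M=1$. For $p\nmid2MD(x)$, diagonalisation and the evaluation of Gauss sums give the stated factor.

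Suppose that $p\,\|\,D(x)$ and $p\nmid2M$. Over $\mathbb Z_p$ the form is equivalent to $u_1b_1^2+u_2b_2^2+u_3b_3^2+pu_4b_4^2$ with units $u_i$. The sum over $b\bmod p^k$ either vanishes for all $t$, or equals a constant of modulus $p^{2k+1/2}$ times $(\frac tp)e(\bar tm/p^k)$ for some integer $m$. The sum of the latter over $t$ has modulus at most $p^{k-1/2}$. So this local factor has modulus at most $p^{3k}$.

The remaining part $q_0$ of $q_1$ has $(q_0,D(x))\le2Ms$, and the first bound applies to it. ∎

Put
$$J(\theta,v)=\int w(u)\,e(\theta F(u)-v\cdot u)\,du,\qquad\mathfrak I(x)=\int_{-\infty}^\infty J(\theta,0)\,d\theta .$$
The function $\mathfrak I$ makes sense for all real $x\ne0$ and is homogeneous of degree zero.

**Lemma 8.** *For $a\ne0$ and $D(x)\ne0$,*
$$|I_q(a)|+q|\partial_qI_q(a)|\ll\frac{\kappa^{1/2}q}{Y|a|}\big(1+|a|X^{-1/2}\big)^{-N}.$$
*Moreover, $|I_q(0)|+q|\partial_qI_q(0)|\ll1$ and $I_q(0)=\mathfrak I(x)+O((q/Z)^{1/2})$. On the unit circle, $\mathfrak I$ is Hölder continuous with exponent $\frac12$.*

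*Proof.* Let $\mu_i$ be the eigenvalues of $F$. Differencing and integration by parts give
$$|J(\theta,v)|^2\ll\int_{|z|\ll1}\Big(1+\frac{|\theta A_xz|}{|x|}\Big)^{-N}dz\ll\prod_i(1+|\theta\mu_i|)^{-1}.$$
Hence
$$J(\theta,v)\ll\min\big((1+|\theta|)^{-3/2},\ \kappa^{1/2}(1+|\theta|)^{-2}\big). \tag{15}$$
Also $J(\theta,v)\ll(1+|v|)^{-N}$ when $|v|$ exceeds a large constant times $|\theta|$. These bounds hold with $w$ replaced by any member of a bounded family in $C_c^\infty$.

Put $r=q/Z\ll1$ and $v=Ya/(qM)$. Then $q\partial_q=r\partial_r-v\cdot\nabla_v$. As in [H1], the divergence theorem shows that $-v\cdot\nabla_v$ replaces $wh$ in the integral by
$$(4w+u\cdot\nabla w)h+2wF\,\partial_th .$$
It therefore suffices to bound integrals of the shape $I_q(a)$ in which $h$ is replaced by one of $h$, $r\partial_rh$ and $t\partial_th$.

Multiply this kernel by a fixed smooth cutoff in $t$ that equals $1$ near $0$ and on $F(\operatorname{supp}w)$. Call the product $k$. By (13), $\int|\partial_t^jk|\,dt\ll r^{-j}$, and so $\hat k(\theta)\ll(1+r|\theta|)^{-N}$. The integral in question equals $\int\hat k(\theta)J(\theta,v)\,d\theta$. By the bounds for $J$, it is $O(1)$ for $v=0$ and $O(\kappa^{1/2}|v|^{-1}(1+r|v|)^{-N})$ for $v\ne0$. Since $r|v|\asymp|a|X^{-1/2}$, both upper bounds follow.

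For the kernel $h$ itself, $\hat k(0)=1+O(r)$ and $\int|tk|\,dt\ll r$. Hence $\hat k(\theta)-1\ll\min(1,r(1+|\theta|))$, and (15) gives the formula for $I_q(0)$.

Finally, the derivative of $J(\theta,0)$ with respect to $x$ along the unit circle is $O((1+|\theta|)^{-1/2})$. Together with (15), this gives the Hölder continuity. ∎

Write
$$\mathfrak a_x(q)=q^{-4}S_q(0),\qquad\mathfrak S(x)=\sum_{q\le X^{1/3}}\mathfrak a_x(q).$$
If $D(x)\ne0$, then Lemma 7 gives
$$\sum_{q\le t}|\mathfrak a_x(q)|\ll X^\varepsilon\log2t. \tag{16}$$

**Lemma 9.** *Let $x\sim X$ be ordinary.*

*(i) If $Y\ge(2X)^{10}$, then $N_x(Y)\ll X^{\varepsilon-1}Y^2$.*

*(ii) If $x$ is typical and $Y\ge2$, then*
$$\mathcal N(x,Y)=\frac{Y^2}{|x|}\mathfrak I(x)\mathfrak S(x)+O\Big((XY)^\varepsilon\big(X^{-201/200}Y^2+(\kappa sX)^{1/2}Y\big)\Big).$$

*Proof.* There are $O(Z^\varepsilon)$ possible values of $q_1\ll Z$. If $Q_x^*(a)\ne0$, then Lemma 7 and the bound $|c_q(n)|\le(q,n)$ give
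$$\sum_{q\ll Z}q^{-3}|S_q(a)|\ll s^{1/2}(Z|a|)^\varepsilon .$$
By Lemma 8, these $a$ contribute $O((\kappa sX)^{1/2}YZ^\varepsilon)$ to (14).

If $Q_x^*(a)=0$, then $c_{q_2}(Q_x^*(a))=\varphi(q_2)$. The character $\chi_x$, restricted to the integers coprime to $2MD(x)$, is non-principal with modulus $O(X^4)$. Writing $\varphi(q_2)/q_2=\sum_{d\mid q_2}\mu(d)/d$, we obtain
$$\sum_{q\le t}q^{-3}S_q(a)\ll X^4s^{1/2}Z^\varepsilon\qquad(t\ll Z).$$
By partial summation and Lemma 8, the non-zero $a$ of this kind contribute $O(X^4(\kappa sX)^{1/2}YZ^\varepsilon)$. If $x$ is typical, they all have $|a|>X^{51/100}$, and the rapid decay in Lemma 8 absorbs the factor $X^4$.

It remains to treat $a=0$. By Lemma 7,
$$q\,\mathfrak a_x(q)=\sum_{mn=q}\chi_x(m)b(n),\qquad\text{with}\quad\sum_n|b(n)|n^{-3/4}\ll X^\varepsilon. \tag{17}$$
Indeed, the Euler factor of $\sum b(n)n^{-z}$ at $p\nmid2MD(x)$ is $1-\chi_x(p)p^{-1-z}$, while $q_1\mathfrak a_x(q_1)\ll q_1^{1/2}$. Put $\Theta(t)=\sum_{q\le t}q\,\mathfrak a_x(q)$. By Lemma 8, for $R\ge1$,
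$$\sum_{q>R}\mathfrak a_x(q)I_q(0)\ll\frac{|\Theta(R)|}R+\int_{R\le t\ll Z}|\Theta(t)|\frac{dt}{t^2}. \tag{18}$$

We always have $\sum_{m\le t}\chi_x(m)\ll\min(t,X^4)\le Xt^{3/4}$, whence $\Theta(t)\ll X^{1+\varepsilon}t^{3/4}$. Take $R=X^5$ in (18), and use (16) for $q\le R$. Since $\kappa s\ll X^4$, we find that
$$\mathcal N(x,Y)\ll X^{\varepsilon-1}Y^2+X^{13/2}YZ^\varepsilon .$$
With $f=1$ and a suitable $\psi$, a dyadic summation gives (i).

Now let $x$ be typical and $t\ge X^{1/3}$. In (17), use property (a) for $n\le tX^{-1/4}$ and the trivial bound for larger $n$. This gives $\Theta(t)\ll tX^{\varepsilon-1/200}$. Take $R=X^{1/3}$ in (18). For $q\le R$, replace $I_q(0)$ by $\mathfrak I(x)$, with an error $O(X^{-1/12})$, and use (16). This proves (ii). ∎

We can now remove the factor $(XY)^\varepsilon$ from the upper bound for a full set of fibres.

**Lemma 10.** *If $X\le Y$, then*
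$$\sum_{x\sim X\text{ ordinary}}N_x(Y)\ll XY^2+X^2Y^{4/3}.$$

*Proof.* If $s\le X^{1/20}$ and $\kappa\le X$, then (6) gives
$$N_x(Y)\ll\Pi(x,Y)\,s^{1/3}\kappa^{7/8}\big(Y^{4/3}+Y^2/X\big).$$
For these $x$, Lemma 1(i) yields
$$\sum_x\big(s^{1/3}\kappa^{7/8}\big)^{16/15}\ll X^2\sum_{d\text{ squarefull}}\ \sum_{t\text{ dyadic}}d^{\varepsilon-29/45}t^{-1/15}\ll X^2 .$$
Hölder's inequality and (7) give the desired bound for their contribution.

By Lemma 1, there are $O(X^{2-1/41})$ other ordinary $x$. If $Y\ge(2X)^{10}$, apply Lemma 9(i) to them. Otherwise apply Lemma 6, whose saving of a power of $X$ now absorbs $(XY)^\varepsilon$. ∎

## 6. The singular series

We write $\tau(f)=\int f\,d\tau$, and similarly for the local measures. On $V\setminus E$ we regard $f_v$ as a function of $y$ alone. Integrating along lines through the origin, we obtain from (2) that
$$\int_{|y|_p=1}\frac{f_p\,dy}{|\mathbf Q(y)|_p}=\Big(1-\frac1p\Big)\tau_p(f_p), \tag{19}$$
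$$\int_{\mathbb R^4}\frac{\psi(|y|^2)f_\infty\,dy}{|\mathbf Q(y)|}=\Psi\tau_\infty(f_\infty),\qquad\int_{\mathbb R^4}\psi(|y|^2|\mathbf Q(y)|)f_\infty\,dy=\tfrac12\Psi\tau_\infty(f_\infty). \tag{20}$$
From now on $0<\eta<1/10$ is fixed, and $o$-terms may depend on $\eta$.

**Lemma 11.** *Uniformly for $B^\eta\le X\le B^{1/4-\eta}$,*
$$\sum_{P\notin\Omega,\ x\sim X}f(P)\,\psi\Big(\frac{H(P)}B\Big)=\Big(\frac{\log2}2\,\Psi\tau(f)+o(1)\Big)B .$$

*Proof.* Put $L=B^{\eta/10}$ and $Y_x=(B/|x|)^{1/2}\asymp Y=(B/X)^{1/2}$. Then $XY^2=B$ and $X^2Y^{4/3}\le B^{1-4\eta/3}$. The points of $E$ with $x\sim X$ number $O(X^2B^\varepsilon)$, because $C$ has genus one, and so they may be included.

Call $x$ *regular* if it is typical and $s,\kappa\le L$. By Lemmas 1 and 3, there are $O(X^{2+\varepsilon}L^{-1/2})$ irregular $x$. By Lemma 6, the ordinary ones among them contribute $o(B)$.

By Möbius inversion, the regular $x$ contribute
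$$\frac14\sum_{x\text{ regular}}\ \sum_{(l,M)=1}\mu(l)\,\mathcal N(x,Y_x/l).$$
The terms with $l>L$ are bounded by $B^\varepsilon\sum_{m>L}\sum_xN_x(O(Y/m))$. By Lemma 6, this is $O(B^\varepsilon(B/L+X^2Y^{4/3}))=o(B)$.

For $l\le L$ we apply Lemma 9(ii). The errors add up to
$$\ll B^{1+\varepsilon}X^{-1/200}+LX^2B^{1/2+\varepsilon}=o(B).$$
By (16), we may complete the sum over $l$ in the main terms and restore the irregular $x$. (The $O(1)$ vectors with $D(x)=0$ have $\mathfrak S(x)\ll X^{1/6}$.) The sum in the lemma therefore equals
$$\frac B4\prod_{p\nmid M}(1-p^{-2})\sum_{q\le X^{1/3}}\sum_{x\sim X}\frac{\mathfrak I(x)\,\mathfrak a_x(q)}{|x|^2}+o(B). \tag{21}$$

The number $\mathfrak a_x(q)$ is $O(q^{-1/2})$ and depends only on $x\bmod qM$. Detect the primitivity of $x$ by a Möbius sum over $k\mid x$ with $(k,qM)=1$, and compare with an integral over squares of side $kqM$. By the Hölder continuity of $\mathfrak I$, the total error from a given $k$ is $O(q^{-1/2}k^{-2}(kq/X)^{1/2})$. This bound is trivially valid when $kq\gg X$. Hence the inner sum in (21) equals
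$$\log2\int_{|x|=1}\mathfrak I(x)\,dx\ \prod_p\alpha_p(v_p(q))+O(X^{-1/2}),$$
where
$$\alpha_p(k)=\sideset{}{^*}\sum_{t\bmod p^k}\int_{|x|_p=1}\int_{\mathbb Z_p^4}f_p(x,y)\,e\big(tQ_x(y)/p^k\big)\,dy\,dx .$$

The primitive $x\in\mathbb Z_p^2$ with $p^j\mid D(x)$ have measure $O(p^{-j})$. So the first bound of Lemma 7 gives $\alpha_p(k)\ll p^{-k}$. The exact evaluation in that lemma, together with (3), gives $\alpha_p(1)\ll p^{-3/2}$. Also $\alpha_p(0)=1-p^{-2}$ for $p\nmid M$. The sum over $q$ thus converges absolutely to $\prod_p\sum_k\alpha_p(k)$.

By orthogonality, $\sum_{k\le n}\alpha_p(k)$ is $p^n$ times the integral of $f_p$ over the $(x,y)$ with $|x|_p=1$ and $p^n\mid x\cdot\mathbf Q(y)$. Integrate over $x$ first. After multiplication by $p^n$, the result is at most $|\mathbf Q(y)|_p^{-1}$ and tends to $(1-1/p)f_p|\mathbf Q(y)|_p^{-1}$. Dominated convergence gives
$$\sum_k\alpha_p(k)=\Big(1-\frac1p\Big)\int_{\mathbb Z_p^4}\frac{f_p\,dy}{|\mathbf Q(y)|_p}.$$
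For $p\nmid M$, the factor $1-p^{-2}$ in (21) restricts this integral to $|y|_p=1$. For $p\mid M$ it is already so restricted. By (19), each prime contributes $(1-1/p)^2\tau_p(f_p)$.

The real place is similar. Let $K_\delta(t)=\delta^{-1}\max(0,1-|t|/\delta)$. By (15), for $|x|=1$ the integral $\int w(y)K_\delta(x\cdot\mathbf Q(y))\,dy$ tends boundedly to $\mathfrak I(x)$ as $\delta\to0$. For fixed $y$, the integral of $f_\infty(x,y)K_\delta(x\cdot\mathbf Q(y))$ over the unit circle is $O(|\mathbf Q(y)|^{-1})$ and tends to $2f_\infty|\mathbf Q(y)|^{-1}$. By (20),
$$\int_{|x|=1}\mathfrak I(x)\,dx=2\Psi\tau_\infty(f_\infty).$$
Substitution into (21) completes the proof. ∎

## 7. Poisson summation

Above the cut we sort the points according to the integer $g$ in (9).

**Lemma 12.** *Suppose that $f_\infty$ vanishes near $E(\mathbb R)$. Then*
$$\sum_{\substack{P\in(V\setminus E)(\mathbb Q)\\ g\le B^{1/2-2\eta}}}f(P)\,\psi\Big(\frac{H(P)}B\Big)=\Big(\frac18-\frac\eta2\Big)\Psi\tau(f)B\log B+o(B\log B).$$

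*Proof.* The function
$$w(y)=\psi(|y|^2|\mathbf Q(y)|)\,f_\infty(\mathbf Q(y)^\perp,y)$$
is smooth, with compact support in the set $\mathbf Q\ne0$. Put $\Phi_{g,k}(y)=f_0(\mathbf Q(y)^\perp/g,y)$ if $(y,g)=1$ and $gk\mid\mathbf Q(y)$, and put $\Phi_{g,k}(y)=0$ otherwise.

If $(y,g)=1$ and $\gcd\mathbf Q(y)=g$, then $y$ is automatically primitive. By (9), the sum in the lemma is therefore
$$\frac12\sum_{g\le B^{1/2-2\eta}}\ \sum_{k\ge1}\mu(k)\sum_{y\in\mathbb Z^4}\Phi_{g,k}(y)\,w\Big(\frac y{(Bg)^{1/4}}\Big).$$
Consider the terms with $g\sim G$, and put $Y=(BG)^{1/4}$ and $K=B^{\eta/2}$.

In the terms with $k>K$, each $y$ occurs for $O(B^\varepsilon)$ pairs $(g,k)$. Write $y=my'$ with $y'$ primitive. The point of $V\setminus E$ above $y'$ has $|x|\ll Y^2/(GK)$ and $|y'|\ll Y/m$. By (12), these terms contribute $O(B^{1+\varepsilon}/K)$.

For $k\le K$ we apply Poisson summation modulo $n=gkM$. The sum over $y$ becomes
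$$Bg\sum_{a\in\mathbb Z^4}\hat\Phi_{g,k}(a)\,\hat w\big((Bg)^{1/4}a/n\big),$$
where $\hat\Phi_{g,k}(a)$ is the mean of $\Phi_{g,k}(y)e(a\cdot y/n)$ over $y\bmod n$.

Since $\Phi_{g,k}$ is invariant under multiplication by units modulo $n$, we may replace the exponential by $c_n(a\cdot y)/\varphi(n)$. This is $O(B^\varepsilon(g,a\cdot y)/g)$. By the bound for lifts that follows (8),
$$\hat\Phi_{g,k}(a)\ll\frac{B^\varepsilon}{g^4}\sum_{P\in C_g}(g,a\cdot P)\ll\frac{B^\varepsilon}{g^3}\sum_{d\mid g}\rho_a(d).$$
For $a\ne0$, Lemma 4 now gives $\sum_{g\sim G}|\hat\Phi_{g,k}(a)|\ll(B|a|)^\varepsilon G^{-2}$. As $\hat w$ decays rapidly, the non-zero frequencies contribute
$$\ll B^\varepsilon K\,Y^4G^{-2}(GK/Y)^4=B^\varepsilon K^5G^2\ll B^{1-\eta}.$$

For squarefree $k$, (8) gives $\hat\Phi_{g,k}(0)\ll(gk)^{\varepsilon-2}$. So we may complete the sum over $k$ in the zero frequency, with an error $O(B^{1+\varepsilon}/K)$. The completed sum is
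$$\beta(g)=\prod_p\beta_p(v_p(g)),\qquad\beta_p(j)=\int_{|y|_p=1,\ |\mathbf Q(y)|_p=p^{-j}}f_p\,dy .$$

Here $\beta_p(j)\ll p^{-2j}$. For good $p\nmid M$ we also have $\beta_p(0)=1+O(p^{-2})$ and $\beta_p(1)=p^{-2}+O(p^{-5/2})$. Hence $\sum_g\beta(g)g^{1-z}$ is the product of $\zeta(1+z)$ and a Dirichlet series that converges absolutely for $\operatorname{Re}z>-\frac12$. By (19), the value of the latter at $z=0$ is $\prod_p(1-1/p)^2\tau_p(f_p)$. Therefore
$$\sum_{g\le G}g\beta(g)=\prod_p\Big(1-\frac1p\Big)^2\tau_p(f_p)\cdot\log G+O(1).$$
By (20), $\hat w(0)=\frac12\Psi\tau_\infty(f_\infty)$. Taking $G=B^{1/2-2\eta}$ gives the lemma. ∎

## 8. The hyperbola method

The two asymptotic formulae do not overlap. The following bounds cover what they miss.

**Lemma 13.** *Let $B\ge3$, $1\le X_1\le X_2$ and $\delta>0$. Among the points outside $\Omega$ with $H\le B$, the number with $X_1\le|x|\le X_2$ is*
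$$\ll B\log(2X_2/X_1)+B(\log B)^{2/3}.$$
*The number with $|x|>B^{1/4}$ and $|\mathbf Q(y)|\le\delta|y|^2$ is $\ll\delta B\log B+B(\log B)^{2/3}$.*

*Proof.* We may assume that $B$ is large. Put $X_0=B^{1/4}(\log B)^{1/2}$. A dyadic range $x\sim X$ with $X\le X_0$ contributes $O(B+X^{4/3}B^{2/3})$, by Lemma 10. The second terms sum to $O(B(\log B)^{2/3})$.

For $X>X_0$, sum Lemma 5 over dyadic $Y\le(B/X)^{1/2}$. This gives $O(\delta B+B^2X^{-4}(\log B)^2)$, and the second terms sum to $O(B)$. For the first claim, take $\delta$ to be a large constant. For the second, note that only $O(\log\log B)$ dyadic ranges lie between $B^{1/4}$ and $X_0$. ∎

Let $f$ be a test function. Write
$$\sum_{P\in V(\mathbb Q)\setminus\Omega}f(P)\,\psi(H(P)/B)=\Sigma^-+\Sigma^+,$$
where $\Sigma^-$ contains the points with $|x|\le B^{1/4}$.

We sum Lemma 11 over dyadic $X$ between $B^\eta$ and $B^{1/4-\eta}$. By Lemma 13, the rest of $\Sigma^-$ is $O(\eta B\log B)+o(B\log B)$, with an implicit constant independent of $\eta$. Letting $\eta\to0$, we obtain
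$$\Sigma^-=\big(\tfrac18\Psi\tau(f)+o(1)\big)B\log B. \tag{22}$$

For $\Sigma^+$, suppose first that $f_\infty$ vanishes near $E(\mathbb R)$. Then all contributing points have $|x|\asymp(B/g)^{1/2}$. For large $B$, the sum in Lemma 12 therefore differs from $\Sigma^+$ in only two ways.

First, it includes points of $\Omega\setminus E$ with $|x|>B^{1/4}$. By (4) and (5), there are $O(B^{3/4+\varepsilon})$ of these. Second, it omits points with $B^{1/4}<|x|\ll B^{1/4+\eta}$, and Lemma 13 bounds their number. Letting $\eta\to0$, we obtain
$$\Sigma^+=\big(\tfrac18\Psi\tau(f)+o(1)\big)B\log B. \tag{23}$$

For a general test function, multiply $f_\infty$ by a smooth cutoff that vanishes near $E(\mathbb R)$ and equals $1$ where $|\mathbf Q(y)|\ge\delta|y|^2$. By Lemma 13, this changes $\Sigma^+$ by $O(\delta B\log B)+o(B\log B)$. The change in $\tau(f)$ tends to $0$ with $\delta$. So (23) holds for every test function.

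We add (22) and (23), and let $\psi$ approximate the indicator function of $[\delta,1]$ from above and below. By Lemma 13, the points outside $\Omega$ of height at most $\delta B$ number $O(\delta B\log B)$. This proves Theorem 1 for test functions and the height $|x||y|^2$. Test functions span a dense subspace of the continuous functions on the compact space $V(\mathbb A)$, so the formula holds for all continuous $f$.

Finally, another adelic metric multiplies the height by a positive continuous function $\lambda$ on $V(\mathbb A)$, and multiplies $\tau$ by $\lambda^{-1}$. Applying the case already proved to a partition of unity on whose supports $\lambda$ is nearly constant, we obtain Theorem 1 in general.

## 9. Proof of Theorem 2

The set $(V\setminus U)(\mathbb A)$ is closed and has measure zero. By Theorem 1, the points of $U(\mathbb Q)\setminus\Omega$ therefore contribute $(c_V+o(1))B\log B$.

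The other points of $U(\mathbb Q)$ lie on fibres for which $D(x)$ is a non-zero square. If such a fibre meets $U$, then its complement in that fibre is contained in a curve, which has $O_{x,U}(B)$ points of height at most $B$. So the fibre contributes $(c(x)+o(1))B\log B$. It remains to justify summation over $x$.

By (4) and (5), the fibres with $|x|>B^{1/300}$ contribute $O(B^{1-1/300+\varepsilon})$ in total. For the others, (6) applies with $Y=(B/|x|)^{1/2}$ when $B$ is large. Since $\Pi(x,Y)\ll|x|^\varepsilon\log B$ and $s\le|D(x)|$, it gives
$$N_x(Y)\ll|x|^{\varepsilon-1}\kappa^{5/8}B\log B .$$

Siegel's theorem [Si, Theorem IX.3.1] states that on an elliptic curve over a number field, the distance from a rational point of height $T$ to a fixed different algebraic point is $\gg T^{-\varepsilon}$. Apply this to $t^2=D(x)$ and its four points with $t=0$. It shows that $\kappa\ll|x|^\varepsilon$ for the $x$ under consideration. Hence the fibre above $x$ contributes $O(|x|^{-1/2}B\log B)$. By (4), the sum of $|x|^{-1/2}$ over these $x$ converges. Dominated convergence now gives the asymptotic formula and the convergence of $\sum c(x)$.

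Suppose finally that $C(\mathbb Q)$ is infinite, and fix $O\in C(\mathbb Q)$. The chord from $O$ to any other rational point of $C$ lies on $V_x$ for some rational $x$. Each $V_x$ is smooth at $O$ and so contains at most two lines through $O$, and each line meets $C$ in at most two points.

Thus infinitely many smooth fibres contain a rational line. For these, $D(x)$ is a square and $c(x)>0$. All but finitely many of them meet $U$, and Theorem 2 follows.
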